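\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\l{\lambda}
\def\o{\omega}
\def\a{\alpha}
\def\eps{\varepsilon}
\def\vs{\varsigma}
\def\LL{{\mathcal L}}
\def\II{{\mathcal I}}
\def\CC{{\mathcal C}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lm}[theo]{Lemma}
\newtheorem{rmk}[theo]{Remark}
\newtheorem{df}[theo]{Definition}

\title{Steady currents, Ohm's law and hyperbolic limit for driven lattice gases in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a one-dimensional lattice gas with an arbitrary finite range interaction, all of whose particles are pushed by a small constant field. We assume neither the gradient condition nor attractiveness, so the steady states are unknown. We prove that the Green--Kubo formula gives the linear response of the current when volume and time go to infinity before the field goes to zero. We also show that, on the hyperbolic scale, the gas follows the entropy solution of the conservation law whose flux is the conductivity. This holds after shocks have formed, and however slowly the field tends to zero.
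\end{abstract}

\section{Introduction}

We consider particles on $\Z$ that interact through exclusion and a finite range potential, and that are all pushed to the right by a field of strength $\l$. This is the driven lattice gas of Katz, Lebowitz and Spohn \cite{KLS}. Our aim is to describe its large scale behaviour when $\l$ is small.

Without the field, the dynamics is reversible with respect to the Gibbs measures. With the field, a current flows and, except for special rates, the invariant measures are unknown. Linear response theory predicts Ohm's law: at density $\rho$ the steady current should be $\l\sigma(\rho)+o(\l)$, with $\sigma$ given by the Green--Kubo formula, see \cite{KLS} and \cite[Part II]{Sp}. On a ring of fixed size, the current can be differentiated in $\l$ by finite dimensional perturbation theory. The prediction, however, concerns the opposite order of limits, and the two orders need not agree. For instance the ABC model, which has two conserved quantities, phase separates on a large ring under an arbitrarily weak bias \cite{EKKM}. To our knowledge, Ohm's law in the thermodynamic limit has remained open for non-gradient gases.

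For one particle in a random environment, the analogous statement is the Einstein relation. It was proved in \cite{GMP}, extended to the response of the whole steady state by Mathieu and Piatnitski \cite{MP}, and recently made quantitative in \cite{BX}. For a tagged particle see \cite{Lo}. In our problem the force acts on infinitely many particles, and no regeneration times are available.

Ohm's law is the special case of a flat profile in a second long-standing problem, which is to derive a hyperbolic conservation law, beyond the time of the first shock, from a particle system that is not attractive. We solve this problem as well in the limit of a weak field.

\medskip
Let $\Omega=\{0,1\}^\Z$. We write $\tau_x\eta=\eta(x+\cdot)$ and $\tau_xg=g\circ\tau_x$. A function is local if it depends on finitely many coordinates. The configuration $\eta^x$ is obtained from $\eta$ by exchanging the values at $x$ and $x+1$, and
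$$\nabla_xg(\eta)=g(\eta^x)-g(\eta),\qquad \o_x(\eta)=\eta(x)-\eta(x+1),\qquad \o=\o_0 .$$

\noindent{\bf Assumption 1.} The energy is $H=\sum_x\tau_xF$, where $F$ is a local function that vanishes at the empty configuration.

\smallskip
\noindent{\bf Assumption 2.} The rate $c$ is a positive local function, and $c(\eta)e^{-H(\eta)}=c(\eta^0)e^{-H(\eta^0)}$ for all $\eta$ with finitely many particles.

\smallskip
The temperature is absorbed in $F$ and is arbitrary. Set $c_x=\tau_xc$. The driven gas $(\eta_t\,;\,t\ge0)$ is the Markov process with generator
$$g\mapsto\sum_x c_x\,e^{\l\o_x/2}\,\nabla_xg .$$
We also consider the gas on a ring with $N$ sites. We view it as a process on $N$-periodic configurations, in which the exchanges at all bonds of $x+N\Z$ occur together. The value $N=\infty$ stands for the line.

\smallskip
\noindent{\bf Assumption 3.} $\l>0$ and $1/\l\le N\le\infty$.

\smallskip
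Let $J_x(t)$ be the net number of jumps from $x$ to $x+1$ up to time $t$. The height function is defined, up to an additive constant, by
$$h(t,x)-h(t,x-1)=\eta_t(x),\qquad h(t,x)=h(0,x)-J_x(t).$$

Let $\nu_\a$ be the Gibbs measure with density $\a\in[0,1]$. For a local $g$, write $\Gamma_g$ for the formal sum $\sum_x\tau_xg$. The {\sl conductivity} is
\begin{equation}\label{sigma}
\sigma(\a)=\frac12\inf_{g\ \rm local}\nu_\a\big(c\,(\o+\nabla_0\Gamma_g)^2\big).
\end{equation}
This is the variational form of the Green--Kubo formula, and $\sigma$ is the product of the compressibility and the bulk diffusion coefficient, see \cite{Sp}, \cite{VY}. We set $\sigma=0$ outside $[0,1]$.

\begin{df}
An initial law has density $\rho$ if $h(0,x)/x\to\rho$ almost surely as $|x|\to\infty$.
\end{df}

This covers shift-ergodic laws on the line, and all laws on a ring with $\rho N$ particles.

\begin{theo}[Ohm's law]\label{t_ohm}
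There is a function $\eps(\l)$, which depends only on $F$ and $c$ and tends to $0$ as $\l\to0$, with the following property. For all $N$, all $\rho$ and every initial law with density $\rho$,
$$\limsup_{t\to\infty}\ \E\,\Big|\frac{J_0(t)}{\l t}-\sigma(\rho)\Big|\le\eps(\l).$$
In particular, the mean current $j$ in any invariant law with density $\rho$ satisfies $|j-\l\sigma(\rho)|\le\l\,\eps(\l)$.
\end{theo}

For general profiles we introduce a length $L$ and set $h^L(t,x)=L^{-1}h(tL/\l,xL)$, interpolating linearly in space.

\begin{theo}[Hyperbolic limit]\label{t_euler}
Let $(\l,L,N)$ run along any sequence such that $\l\to0$ and $\l L\to\infty$. Suppose that $h^L(0,\cdot)$ converges, locally uniformly and in probability, to a deterministic function $u_0$. Then, for every $t\ge0$, $h^L(t,\cdot)$ converges in the same sense to $u(t,\cdot)$, where $u$ is the Lipschitz viscosity solution of
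\begin{equation}\label{HJ}
\partial_tu+\sigma(\partial_xu)=0,\qquad u(0,\cdot)=u_0 .
\end{equation}
\end{theo}

Thus the empirical density converges weakly to $\rho=\partial_xu$, which is the entropy solution of $\partial_t\rho+\partial_x\sigma(\rho)=0$. (See \cite{KR} for the equivalence with Kruzhkov's formulation when the flux is Lipschitz.) No upper bound on $L$ in terms of $\l$ is imposed. In particular one may let $L\to\infty$ first and $\l\to0$ afterwards.

\medskip
Our starting point is an idea from \cite{MP}. There, the steady state of a forced diffusion is regarded not as a measure but as a linear functional on divergences of vector fields. The norm of this functional is of the order of the force, uniformly in time \cite[Theorem 1.3 and Lemma 3.1]{MP}, and its first order term is then identified through the corrector.

Applied directly to the gas, this idea only says that the current is an average of $\l\sigma$ over the local density. It does not prevent the density from varying on scales much larger than $1/\l$. We therefore change the point of view. We weight each site $x$ by $\exp(\theta h(t,x))$, corrected by a test profile, with $\theta$ a large multiple of $\l$. The weighted state describes the gas seen from the highest point of its height function. It still obeys a bound of the type found in \cite{MP}, see Lemma \ref{l_H-1}. Moreover, the weight forces the local density to be close to the slope of the test profile. The outcome is a maximum principle, Proposition \ref{p_main}, which holds although the dynamics is not monotone.

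\medskip
The rest of the paper is arranged as follows. Section \ref{s_eq} gathers the equilibrium results we use. In Section \ref{s_cont} we introduce weighted states and prove the uniform bound on divergences. In Section \ref{s_weak} we let $\l$ tend to $0$ and construct weak steady states. In Section \ref{s_fdt} we compute their current and deduce the maximum principle. Theorems \ref{t_ohm} and \ref{t_euler} are proved in Section \ref{s_ohm}. Appendix A illustrates the argument on a parabolic equation.

\begin{rmk}
Hyperbolic limits with shocks are known, at a fixed field, for attractive systems \cite{Re}, \cite{BGRS}. Without attractiveness, the closest results are those of Fritz and T\'oth \cite{FT} and Fritz and Nagy \cite{FN}, obtained by compensated compactness. They concern models with explicit product invariant measures, and they require a symmetric part so strong that, in our notation, $\l^2L\to0$. On the other hand, \cite{FT} treats a system of conservation laws, which we do not. For non-gradient gases, the hydrodynamic limit is due to Varadhan and Yau \cite{VY} when $\l=0$. The regime where $\l L$ stays bounded is treated in \cite{BFG}.

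Several ingredients of our proof have earlier sources. Exponentials of the height go back to G\"artner \cite{Ga}, and exponential weights as a substitute for a maximum appear in \cite{Ev}. The local entropy estimate follows the method of Holley and Stroock \cite{HS} and Fritz \cite{Fr}. Entropy production was used for the linear response of a tagged particle in \cite{Lo}.

We do not claim that the limits $t\to\infty$ or $L\to\infty$ exist at a fixed $\l$, and we obtain no rate for $\eps(\l)$. The height function is essential to the proof, and the problem remains open in higher dimensions.
\end{rmk}

\section{Homogenization at equilibrium}\label{s_eq}

We call $\psi$ {\sl odd} at the bond $x$ if $\psi(\eta^x)=-\psi(\eta)$, and {\sl even} if $\psi(\eta^x)=\psi(\eta)$. When no bond is mentioned, $x=0$. The functions $c_x\psi$, with $\psi$ odd at $x$, play the role of the divergences in \cite{MP}.

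\subsection{Gibbs measures and closed forms}

For each activity in $(0,\infty)$ there is a unique Gibbs measure for $H$. It is a mixing Markov chain of finite order, with trivial tail. Its density is an increasing function of the activity and takes every value in $(0,1)$. With $\nu_0$ and $\nu_1$ the Dirac masses at the constant configurations, the map $\a\mapsto\nu_\a$ is weakly continuous on $[0,1]$. By {\bf Assumption 2},
\begin{equation}\label{rev}
\nu_\a(c_x\psi)=0\quad\hbox{for every $x$ and every local $\psi$ that is odd at $x$.}
\end{equation}
The converse statement is the description of canonical Gibbs measures.

\begin{theo}[\cite{Ge}]\label{t_georgii}
A shift-invariant probability measure that satisfies \eqref{rev} is a mixture of the measures $\nu_\a$, $\a\in[0,1]$.
\end{theo}

Let $0<\a<1$. We equip the odd functions in $L^2(\nu_\a)$ with the scalar product $\langle\xi,\xi'\rangle_\a=\frac12\nu_\a(c\,\xi\xi')$. Let $\mathcal E_\a$ be the closure of $\{\nabla_0\Gamma_g\,:\,g\hbox{ local}\}$. By \eqref{sigma}, $\sigma(\a)$ is the squared distance from $\o$ to $\mathcal E_\a$.

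An odd function $\xi$ is {\sl closed} if the following holds for $\nu_\a$-almost all $\eta$: for every finite path $\eta_{(0)}=\eta$, $\eta_{(i)}=(\eta_{(i-1)})^{y_i}$, that returns to $\eta$, we have $\sum_i\tau_{y_i}\xi(\eta_{(i-1)})=0$. The function $\o$ is closed.

\begin{theo}[\cite{VY}]\label{t_VY}
For $0<\a<1$, the closed elements of $L^2(\nu_\a)$ form the space $\R\o+\mathcal E_\a$. The function $\sigma$ is continuous.
\end{theo}

The mixing condition of \cite{VY} always holds for a finite range interaction in one dimension. Continuity at $0$ and $1$ follows from $0\le\sigma(\a)\le\langle\o,\o\rangle_\a$.

\subsection{A gradient current}

It is known that every one-dimensional Gibbs measure is reversible for some gradient dynamics \cite{KLS}, \cite{Na}. We use an explicit version of this fact.

\begin{lm}\label{l_grad}
There exist a local function $w$ and a rate $c^*$ satisfying {\bf Assumption 2} such that $\tau_1w-w=c^*\o$. Moreover $\bar w(\a)=\nu_\a(w)$ is a continuous and strictly decreasing map from $[0,1]$ onto $[0,1]$.
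\end{lm}

\begin{proof}
Let $\delta_x\eta$ be obtained from $\eta$ by deleting the site $x$ and moving all sites on its right one step to the left. On finite configurations, $H(\eta)-H(\delta_0\eta)$ coincides with a local function. Set
$$w(\eta)=(1-\eta(0))\,e^{H(\eta)-H(\delta_0\eta)},\qquad\hbox{so that}\quad \tau_1w(\eta)=(1-\eta(1))\,e^{H(\eta)-H(\delta_1\eta)}.$$
If $\eta(0)=\eta(1)$, these two values agree, and we put $c^*=c$. Otherwise we put $c^*(\eta)=e^{H(\eta)-H(\eta')}$, where $\eta'$ is obtained by deleting the empty site of $\{0,1\}$. Then $\tau_1w-w=c^*\o$. Since $\eta$ and $\eta^0$ give the same $\eta'$, {\bf Assumption 2} holds for $c^*$.

Fix an activity, and let $\Xi_n$ be the partition function on $n$ sites with empty boundary conditions. The mean of $w$ under the corresponding Gibbs measure on $[-n,n]$ is $\Xi_{2n}/\Xi_{2n+1}$. By the Perron--Frobenius theorem this tends to $e^{-P}$, where $P$ is the pressure. The pressure increases strictly with the activity. Finally, $\bar w$ is continuous, $\bar w(0)=1$ and $\bar w(1)=0$.
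\end{proof}

Put $\o^*=(c^*/c)\,\o$, which is odd. For $0<\a<1$ define
$$\sigma^*(\a)=\langle\o^*,\o\rangle_\a>0,\qquad q(\a)=\sigma(\a)/\sigma^*(\a),$$
and put $q(0)=q(1)=1$.

\begin{lm}\label{l_harm}
The function $q$ is bounded above and away from $0$. If $\xi\in L^2(\nu_\a)$ is closed and $\o+\xi$ is orthogonal to $\mathcal E_\a$, then
\begin{equation}\label{harm}
\langle\o,\o+\xi\rangle_\a=\sigma(\a)+q(\a)\,\langle\o^*,\xi\rangle_\a .
\end{equation}
\end{lm}

\begin{proof}
For a local $g$ and all large $l$, \eqref{rev} gives
$$\langle\o^*,\nabla_0\Gamma_g\rangle_\a=-\sum_{|x|\le l}\nu_\a\big(g\,\tau_x(c^*\o)\big)=-\nu_\a\big(g\,(\tau_{l+1}w-\tau_{-l}w)\big).$$
By mixing, the right-hand side tends to $0$. Hence $\o^*$ is orthogonal to $\mathcal E_\a$. Let $\o^\perp$ be the projection of $\o$ on $\mathcal E_\a^\perp$. Then $\langle\o,\o^\perp\rangle_\a=\sigma$ and $\langle\o^*,\o^\perp\rangle_\a=\sigma^*$. Since $c^*/c$ is bounded above and away from $0$, we have $\sigma\le C\sigma^*$ and $(\sigma^*)^2\le\langle\o^*,\o^*\rangle_\a\,\sigma\le C\sigma^*\sigma$. This proves the bounds on $q$.

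By Theorem \ref{t_VY}, $\o+\xi=b\,\o^\perp$ for some real $b$. The scalar product with $\o^*$ gives $b=1+\langle\o^*,\xi\rangle_\a/\sigma^*$. The scalar product with $\o$ then gives \eqref{harm}.
\end{proof}

We shall use the continuous and strictly increasing function
\begin{equation}\label{d}
d(\a)=\int_{\bar w(\a)}^1q\big(\bar w^{-1}(s)\big)\,ds,\qquad \a\in[0,1].
\end{equation}

\section{Continuity of weighted states}\label{s_cont}

\subsection{The gas seen from its highest point}

Let $\varphi\in C^2([0,\infty)\times\R)$ have first and second derivatives bounded by $B$. Let $L\ge1/\l$, let $\kappa$ be a real number with $|\kappa|\ge20$, and set
$$\theta=\kappa\l,\qquad n=\lceil1/|\theta|\rceil .$$
Throughout, $|\theta|$ is small, and so $n\le N/10$ by {\bf Assumption 3}. In this section, constants depend only on $F$, $c$ and $B$. The initial height function is deterministic. Define
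$$Z_x(t)=\exp\Big(\theta\big[h(t,x)-L\varphi(\l t/L,x/L)\big]\Big),\qquad \Phi(t)=\sum_{x\in\Z}\E Z_x(t).$$
We assume $\Phi(0)<\infty$. The rates are bounded, so $\E Z_x(t)\le e^{Ct}Z_x(0)$, and $\Phi$ is finite and continuous. Sections \ref{s_cont} to \ref{s_fdt} are devoted to the following maximum principle.

\begin{prop}\label{p_main}
For every $\delta>0$ there is $k\ge20$ with the following property. For every $B$ there are positive constants $A,\l_0,L_0$ such that, if $|\kappa|=k$, $\l\le\l_0$, $\l L\ge L_0$ and
\begin{equation}\label{super}
\mathrm{sign}(\kappa)\,\big(\partial_t\varphi+\sigma(\partial_x\varphi)\big)\ge\delta\quad\hbox{everywhere},
\end{equation}
then $\Phi(t)\le A\,\Phi(0)$ for all $t\ge0$.
\end{prop}

Write $p_x(t)=\partial_x\varphi(\l t/L,x/L)$. Given $s>0$, set $I=\int_0^s\Phi(t)\,dt$. The {\sl weighted state} is the probability measure on $[-B,B]\times\Omega$ defined by
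$$m^\l(G)=\frac1I\int_0^s\sum_x\E\big[Z_x(t)\,G(p_x(t),\tau_x\eta_t)\big]\,dt .$$

An exchange at $y$ changes $h(t,y)$ by $-\o_y$ and leaves the neighbouring heights unchanged. Let $(K_y)$ be a probability vector, and let $Z^K(t)$ be defined as $Z_0(t)$, with $h(t,0)$ replaced by $\sum_yK_yh(t,y)$. Suppose that $K$ is supported in $[-3n,3n]$ and that $g$ depends only on the sites in this interval. Then, on the line as well as on the ring, Dynkin's formula reads
\begin{equation}\label{dynkin}
\frac d{dt}\E\big[Z^Kg(\eta_t)\big]=\E\big[Z^K(\LL^Kg-\beta_tg)(\eta_t)\big],
\end{equation}
where $\beta_t=\theta\l\,\partial_t\varphi(\l t/L,0)=O(\theta^2)$ and
$$\LL^Kg(\eta)=\sum_yc_ye^{\l\o_y/2}\big(e^{-\theta K_y\o_y}g(\eta^y)-g(\eta)\big).$$
The same holds after any translation. We write $\LL$ for $\LL^K$ when $K$ is the unit mass at $0$.

The next lemma is our counterpart of \cite[Lemma 3.1]{MP}.

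\begin{lm}\label{l_H-1}
Let $\psi(p,\eta)$ be bounded, measurable and odd, and let it depend on $\eta$ only through the sites in $[-n,n]$. Then, for all $s>0$,
$$|m^\l(c\psi)|\le C\Big(\theta^2+\frac{\Phi(0)}I\Big)^{1/2}\Big(m^\l(\psi^2)+e^{-n}\|\psi\|_\infty^2\Big)^{1/2}.$$
\end{lm}

\subsection{Local entropy production}

Let $Q=\{0,\dots,n-1\}$, and let $K$ be uniform on $Q$. Write $\nu=\nu_{1/2}$ and define
$$\mu_t(g)=\E[Z^K(t)g(\eta_t)],\qquad z_t=\mu_t(1),\qquad \hat\mu_t=\mu_t+e^{-n}z_t\,\nu .$$
We often omit the time index.

Choose $r\ge1$ such that $c$ depends only on the sites in $[-r,r]$. Let $\Lambda_j=[-j,j]$, and call the bond $y$ interior to $\Lambda_j$ if $|y|\le j-r$. For such a bond and for $\zeta\in\{0,1\}^{\Lambda_j}$, put
$$a=a(\zeta)=c_y(\zeta)\,\hat\mu(\eta|_{\Lambda_j}=\zeta),\qquad a'=a(\zeta^y),$$
and define
$$\II^j_y=\sum_\zeta T(a,a'),\qquad T(a,a')=\frac{(a-a')^2}{a+a'} .$$
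We have $\II_y^j\le Cz$. Since $T$ is convex and homogeneous, $\II^j_y$ increases with $j$. If $\psi$ is odd at $y$ and depends only on $\Lambda_j$, then $\hat\mu(c_y\psi)=\frac12\sum_\zeta(a-a')\psi$. Therefore, by the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|\hat\mu(c_y\psi)|\le C\big(\II^j_y\,\hat\mu(\psi^2)\big)^{1/2},\qquad \sum_\zeta|a-a'|\le C(z\,\II_y^j)^{1/2}.
\end{equation}

\begin{lm}\label{l_ent}
Let $\bar z=\int_0^sz_t\,dt$. Then
$$\int_0^s\sum_{y\in Q}\II_y^{2n}\,dt\le C\big(nz_0+\bar z/n\big).$$
\end{lm}

\begin{proof}
Fix $j$ with $2n\le j\le3n$, and put $r'=r+1$. Let $f$ be the density of $\hat\mu$ with respect to $z\nu$ on $\Lambda_j$. Then $e^{-n}\le f\le e^{Cn}$, so $|\log f|\le Cn$. The entropy $S=z\,\nu(f\log f)$ satisfies $0\le S\le Cnz$.

Since $\nu(f)=1+e^{-n}$ is constant, $dS/dt=(\partial_t\hat\mu)(\log f)$. We apply \eqref{dynkin}. Replacing $\mu$ by $\hat\mu$ costs $O(e^{-n}n^2z)$, and the term containing $\beta_t$ is $O(\theta^2nz)$. Thus
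\begin{equation}\label{dS}
\frac{dS}{dt}\le\sum_y\hat\mu\big(c_ye^{\gamma_y\o_y}\nabla_y\log f\big)+\hat\mu(V\log f)+C|\theta|z,
\end{equation}
where $\gamma_y=\l/2-\theta K_y=O(|\theta|)$ and
$$V=\LL^K1=-\frac\theta n\sum_{y\in Q}c_y\o_y+O(\theta^2).$$
Put $\tilde a=ae^{\gamma_y\o_y}$ and $\tilde a'=\tilde a(\zeta^y)=a'e^{-\gamma_y\o_y}$. Each of $T(a,a')$ and $T(\tilde a,\tilde a')$ is at most $C$ times the other, plus $C\theta^2(a+a')$.

\smallskip
{\sl Interior bonds.} By \eqref{rev}, the marginal of $c_y\nu$ on $\Lambda_j$ is invariant under $\zeta\mapsto\zeta^y$. Hence
$$-\nabla_y\log f=\log(a/a')=\log(\tilde a/\tilde a')-2\gamma_y\o_y .$$
We use the inequality $(\tilde a-\tilde a')\log(\tilde a/\tilde a')\ge2T(\tilde a,\tilde a')$. The term of index $y$ in \eqref{dS} equals
\begin{align*}
-\frac12\sum_\zeta(\tilde a-\tilde a')\big(\log(\tilde a/\tilde a')-2\gamma_y\o_y\big)
&\le-\frac12\sum_\zeta T(\tilde a,\tilde a')+\frac{\gamma_y^2}2\sum_\zeta(\tilde a+\tilde a')\\
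&\le-2\eps_0\,\II_y^j+C\theta^2z,
\end{align*}
for a constant $\eps_0>0$.

\smallskip
{\sl Boundary bonds.} At most $2r+1$ other bonds contribute, and they are interior to $\Lambda_{j+r'}$. For such a bond, compute $\tilde a$ in $\Lambda_{j+r'}$, while $f$ remains the density on $\Lambda_j$. The term of index $y$ equals
$$\sum_{\zeta:\,\tilde a>\tilde a'}(\tilde a-\tilde a')\log\frac{f(\zeta^y)}{f(\zeta)}
\le\Big(\sum_\zeta T(\tilde a,\tilde a')\Big)^{1/2}\Big(2\sum_\zeta\tilde a\,\frac{f(\zeta^y)}{f(\zeta)}\Big)^{1/2},$$
where we used $(\log^+x)^2\le x$. Writing $\nu(\zeta|_{\Lambda_j})$ for the probability of the cylinder, we have
$$\tilde a(\zeta)\le Cz\,\nu(\zeta|_{\Lambda_j})f(\zeta)\le Cz\,\nu(\zeta^y|_{\Lambda_j})f(\zeta).$$
Only $2r'$ sites lie outside $\Lambda_j$, so the last sum is at most $Cz$. The term of index $y$ is therefore at most $C(z\,\II_y^{j+r'})^{1/2}+C|\theta|z$.

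\smallskip
{\sl The potential.} For $y\in Q$ we have
$$\hat\mu(c_y\o_y\log f)=\frac12\sum_\zeta\o_y\big(a\log f(\zeta)-a'\log f(\zeta^y)\big).$$
The ratio $a/f(\zeta)=a'/f(\zeta^y)$ is common to both terms, and $x\log x$ is $Cn$-Lipschitz on the interval $[e^{-n},e^{Cn}]$. So this quantity is at most $Cn\sum_\zeta|a-a'|$ in absolute value. By \eqref{CS},
$$|\hat\mu(V\log f)|\le C|\theta|\sum_{y\in Q}(z\,\II_y^j)^{1/2}+C\theta^2nz\le\eps_0\sum_{y\in Q}\II^j_y+C|\theta|z .$$

\smallskip
{\sl Conclusion.} Let $D_j$ be the integral over $[0,s]$ of the sum of $\II_y^j$ over all bonds interior to $\Lambda_j$. By monotonicity in $j$, the same integral of $\II_y^{j+r'}$ over the boundary bonds is at most $D_{j+r'}-D_j$. Integrating \eqref{dS}, we get
\begin{equation}\label{SV}
D_j\le C_1\big(nz_0+\bar z/n\big)+C_1\big(\bar z\,(D_{j+r'}-D_j)\big)^{1/2},\qquad 2n\le j\le3n .
\end{equation}
Suppose that $D_{2n}\ge M_0(nz_0+\bar z/n)$ with $M_0\ge2C_1$, and put $x_i=D_{2n+ir'}/\bar z$. Then $x_0\ge M_0/n$. By \eqref{SV},
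$$x_{i+1}\ge x_i+\eps_1x_i^2\quad\hbox{for }i\le n/r',\qquad\hbox{where }\eps_1=(2C_1)^{-2}.$$
From level $x$, this sequence reaches level $2x$ in at most $1+1/(\eps_1x)$ steps. Hence $i$ doublings take at most $i+2n/(\eps_1M_0)$ steps. If $M_0\ge4r'/\eps_1$, there is room for $\lfloor n/(2r')\rfloor$ doublings. For large $n$ this contradicts the trivial bound $x_i\le Cn$. The lemma follows.
\end{proof}

\subsection{Proof of Lemma \ref{l_H-1}}

For $y\in Q$ we have $Z_y=Z^Ke^{\chi}$, where $\chi$ is a function of $t$ and of the configuration in $Q$. It satisfies $|\chi|\le C$ and $|\nabla_y\chi|\le|\theta|$. In particular, $\E Z_y$ is comparable to $z$.

Put $\psi_y=\psi(p_y(t),\tau_y\,\cdot)$, and split $e^\chi$ into its even and odd parts at the bond $y$. The odd part is $O(|\theta|)$. The product of $\psi_y$ and the even part is odd, so by \eqref{rev} we may replace $\mu$ by $\hat\mu$ in the corresponding term and apply \eqref{CS}. This yields
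\begin{align*}
\big|\E[Z_yc_y\psi_y]\big|&\le C\big(\II_y^{2n}+\theta^2z\big)^{1/2}\hat\mu(\psi_y^2)^{1/2}\\
&\le C\big(\II_y^{2n}+\theta^2z\big)^{1/2}\big(\E[Z_y\psi_y^2]+e^{-n}\|\psi\|_\infty^2\,\E Z_y\big)^{1/2}.
\end{align*}
By Lemma \ref{l_ent},
$$\int_0^s\sum_{y\in Q}\big(\II_y^{2n}+\theta^2z\big)\,dt\le C\sum_{y\in Q}\Big(Z_y(0)+\theta^2\int_0^s\E Z_y\,dt\Big).$$
The same estimates hold in each block of the partition of $\Z$ into translates of $Q$. We sum over $y\in\Z$, integrate in time and use the Cauchy--Schwarz inequality. \qed

\section{Construction of weak steady states}\label{s_weak}

In this section $\kappa$ and $B$ are fixed. All the other data, namely $\l$, $L$, $N$, $\varphi$, $s$ and the initial height, vary along a sequence such that
\begin{equation}\label{seq}
\l\to0,\qquad\l L\to\infty,\qquad\Phi(0)+\Phi(s)=O(\l^2I).
\end{equation}
Let $\CC$ be the set of functions $G(p,\eta)$ that are $C^1$ in $p\in[-B,B]$ and local in $\eta$. Shifts and exchanges act on $\eta$ only. After extracting a subsequence, $m^\l$ converges weakly to a probability measure $m$.

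\subsection{Approximate invariance}

Let $\Delta_y(\eta)$ be the height at $-y$ minus the height at $0$. It is a local function, and $\Delta_1=-\eta(0)$. For $y\ne0$ we have $\nabla_0\Delta_y=\o$, so $\Delta_y+\o/2$ is even.

\begin{lm}
For $G\in\CC$ and $y\in\Z$,
\begin{align}
m^\l(\LL G)&=O(\l^2),\label{stat}\\
\l^{-1}m^\l(\tau_yG-G)&\longrightarrow\kappa\,m\big((\Delta_y+yp)\,G\big).\label{shift}
\end{align}
\end{lm}

\begin{proof}
Apply \eqref{dynkin} at each site $x$ to $G(p_x(t),\tau_x\,\cdot)$, sum over $x$, integrate over $[0,s]$ and divide by $I$. The boundary terms are $O(\l^2)$ by \eqref{seq}. So is the term containing $\beta_t$. The time dependence of $p_x$ contributes $O(\l/L)=O(\l^2)$. This proves \eqref{stat}.

Next we shift the summation index in the definition of $m^\l$. We have $p_{x-y}=p_x+O(1/L)$ and
$$Z_{x-y}=Z_x\exp\big(\theta\,[\Delta_y(\tau_x\eta_t)+yp_x+O(1/L)]\big).$$
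Hence $m^\l(\tau_yG)=m^\l\big(Ge^{\theta(\Delta_y+yp)}\big)+O(1/L)$. Since $1/L=o(\l)$, we obtain \eqref{shift}.
\end{proof}

By \eqref{shift}, $m$ is shift-invariant. By Lemma \ref{l_H-1} and \eqref{seq}, $m(c\psi)=0$ for all odd $\psi\in\CC$. Applying Theorem \ref{t_georgii} conditionally on $p$, we find a probability measure $\pi$ such that
$$m=\int\delta_p\otimes\nu_\a\ \pi(dp,d\a).$$
Under $m$, the variable $\a$ is almost surely the limit of the average $\bar\eta_l$ of $\eta$ over $[-l,l]$. We regard it as a function of $\eta$.

\subsection{The first order term}

\begin{prop}\label{p_weak}
Along a further subsequence, there is an odd function $\xi\in L^2(m)$ with the following properties.
\begin{itemize}
\item[(i)] Put $\xi_y=\tau_y\xi$ for $y\ne0$, and $\xi_0=\xi+\kappa\o$. For every $y$ and every $\psi\in\CC$ that is odd at $y$,
\begin{equation}\label{first}
\l^{-1}m^\l(c_y\psi)\longrightarrow\tfrac12\,m(c_y\xi_y\psi).
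\end{equation}
\item[(ii)] For $\pi$-almost all $(p,\a)$ with $0<\a<1$, the function $\xi(p,\cdot)$ is closed in $L^2(\nu_\a)$, and $\o+\xi(p,\cdot)$ is orthogonal to $\mathcal E_\a$.
\end{itemize}
\end{prop}

Following the terminology of \cite{MP}, we call the functional in \eqref{first} a {\sl weak steady state}.

\begin{proof}
(i) By Lemma \ref{l_H-1}, the functionals $\psi\mapsto\l^{-1}m^\l(c\psi)$ are uniformly bounded in the supremum norm on the odd functions of any fixed set of sites. By a diagonal argument they converge for all odd $\psi\in\CC$. By the same lemma, the limit is bounded by $C\|\psi\|_{L^2(m)}$. The Riesz theorem provides an odd $\xi_0\in L^2(m)$ such that \eqref{first} holds for $y=0$. We define $\xi=\xi_0-\kappa\o$.

Let $y\ne0$, and let $\psi$ be odd at $0$. By \eqref{shift},
$$\l^{-1}m^\l\big(\tau_y(c\psi)\big)\longrightarrow\tfrac12m(c\xi_0\psi)+\kappa\,m\big(c\psi(\Delta_y+yp)\big).$$
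Since $\Delta_y+yp+\o/2$ is even, the last term equals $-\frac\kappa2m(c\o\psi)$. The limit is thus $\frac12m(c\xi\psi)$, which is \eqref{first} because $m$ is shift-invariant.

\smallskip
(ii) We first prove closedness. Let $R_yG(\eta)=G(\eta^y)e^{-\nabla_yH(\eta)}$. By {\bf Assumption 2}, $R_yG-G=c_y\nabla_y(G/c_y)$, and $\nabla_y(G/c_y)$ is odd at $y$. It follows that
\begin{equation}\label{adj}
m(G'\,R_yG)=m\big(G'(\eta^y)\,G\big)\qquad\hbox{for }G\in\CC,\ G'\in L^2(m).
\end{equation}
It also follows from \eqref{first} that
$$\l^{-1}m^\l(R_yG-G)\longrightarrow\tfrac12m\big(\xi_y(R_yG-G)\big)=-m(\xi_yG).$$

Fix a finite interval $\Lambda$, a configuration $\zeta$ on $\Lambda$, and exchanges $y_1,\dots,y_l$ inside $\Lambda$ that lead from $\zeta$ back to $\zeta$. If $G\in\CC$ vanishes outside $\{\eta|_\Lambda=\zeta\}$, then $R_{y_l}\cdots R_{y_1}G=G$. We write the difference of the two sides as a telescopic sum, apply $\l^{-1}m^\l$, pass to the limit and use \eqref{adj}:
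$$0=\sum_im\big(\xi_{y_i}\,R_{y_{i-1}}\cdots R_{y_1}G\big)=m\Big(G\sum_i\xi_{y_i}(\eta_{(i-1)})\Big).$$
The terms $\kappa\o$ coming from the bond $0$ add up to zero, because a closed path carries no net flux through this bond. Hence $\sum_i\tau_{y_i}\xi(\eta_{(i-1)})=0$, $m$-almost surely on $\{\eta|_\Lambda=\zeta\}$. There are countably many choices of $\Lambda$, $\zeta$ and the path, so $\xi(p,\cdot)$ is closed for $\pi$-almost all $(p,\a)$.

We turn to orthogonality. For $G\in\CC$,
$$\LL G=\sum_yc_y\Big(1+\frac\l2\o_y\Big)\nabla_yG-\theta c\,\o\,G(\eta^0)+O(\l^2).$$
We divide \eqref{stat} by $\l$ and use \eqref{first}. Since $m(c\,\o\,G(\eta^0))=\frac12m(c\,\o\nabla_0G)$, the two terms containing $\kappa$ cancel, and we are left with
$$\sum_ym\big(\tau_y(c(\o+\xi))\,\nabla_yG\big)=0 .$$
Take $G=g(\eta)\Psi(p,\bar\eta_l)$, with $g$ local and $\Psi$ smooth. Only two exchanges modify $\bar\eta_l$, and their contribution is $O(1/l)$. Letting $l\to\infty$ and using shift invariance, we get
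$$m\big(\Psi(p,\a)\,c\,(\o+\xi)\,\nabla_0\Gamma_g\big)=0 .$$
The function $\Psi$ is arbitrary, and the local functions have a countable basis. This proves (ii).
\end{proof}

\section{Fluctuation-dissipation relation}\label{s_fdt}

\subsection{The current of a weak steady state}

We keep the setting of Section \ref{s_weak}. The next lemma expresses the current as the sum of an Ohmic term and a diffusive term. The latter has the sign of $\kappa$.

\begin{lm}\label{l_fdt}
We have $p\in[0,1]$ $\pi$-almost surely, and
\begin{equation}\label{fdt}
\tfrac12\,m\big(c\,\o\,(\o+\xi)\big)=\int\sigma(\a)\,d\pi+\kappa\int\big(d(\a)-d(p)\big)(\a-p)\,d\pi .
\end{equation}
\end{lm}

\begin{proof}
Put $v(p,\a)=\langle\o^*,\xi(p,\cdot)\rangle_\a$, with $v=0$ when $\a\in\{0,1\}$. It is $\pi$-integrable. By Proposition \ref{p_weak} and Lemma \ref{l_harm}, the left-hand side of \eqref{fdt} equals
$$\int\big(\sigma(\a)+q(\a)\,v\big)\,d\pi .$$
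We compute the second term from \eqref{shift} with $y=1$, that is, from
\begin{equation}\label{shift1}
\l^{-1}m^\l(\tau_1G-G)\longrightarrow-\kappa\,m\big((\eta(0)-p)\,G\big).
\end{equation}

Choosing $G=\Psi(p)$ shows that
\begin{equation}\label{mean}
\int\Psi(p)\,(\a-p)\,d\pi=0\qquad\hbox{for every continuous }\Psi .
\end{equation}
In other words $p$ is the conditional mean of $\a$ given $p$. In particular $p\in[0,1]$.

Next choose $G=\prod_{i=1}^{b}\tau_{il}w$, with $b\ge1$ and $l$ large. By Lemma \ref{l_grad},
$$\tau_1G-G=\sum_{i=1}^b\tau_{il}(c\,\o^*)\prod_{j<i}\tau_{jl+1}w\prod_{j>i}\tau_{jl}w .$$
The two products do not depend on the sites $il$ and $il+1$. So the $i$-th term is $c_{il}$ times a function that is odd at $il$, and \eqref{first} applies to it. Thus \eqref{shift1} becomes
$$\frac12\sum_{i=1}^bm\Big(\tau_{il}(c\,\o^*\xi)\prod_{j<i}\tau_{jl+1}w\prod_{j>i}\tau_{jl}w\Big)=-\kappa\,m\big((\eta(0)-p)\,G\big).$$
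Let $l\to\infty$. Under each $\nu_\a$ the factors become independent. By dominated convergence,
\begin{equation}\label{poly}
\int P'(\bar w(\a))\,v\,d\pi=-\kappa\int P(\bar w(\a))\,(\a-p)\,d\pi
\end{equation}
for $P(x)=x^b$. By linearity and \eqref{mean}, this holds for all polynomials.

The function $q\circ\bar w^{-1}$ is bounded, and it is continuous on $(0,1)$. Choose polynomials $P$ with $P(1)=0$ whose derivatives converge to $-q\circ\bar w^{-1}$, boundedly and pointwise on $(0,1)$. Then $P\circ\bar w$ converges boundedly to the function $d$ of \eqref{d}, and \eqref{poly} gives
$$\int q(\a)\,v\,d\pi=\kappa\int d(\a)\,(\a-p)\,d\pi .$$
By \eqref{mean} we may subtract $d(p)$ from $d(\a)$.
\end{proof}

\subsection{Proof of Proposition \ref{p_main}}

Since $\sigma$ is continuous and $d$ is continuous and strictly increasing, we can choose $k\ge20$ such that
\begin{equation}\label{k}
|\sigma(\a)-\sigma(p)|\le\frac\delta2+k\big(d(\a)-d(p)\big)(\a-p)\qquad\hbox{for all }\a,p\in[0,1].
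\end{equation}

For any $s>0$, formula \eqref{dynkin} with $g=1$ gives
\begin{equation}\label{growth}
\Phi(s)-\Phi(0)=I\,m^\l(\LL1)-\theta\l\int_0^s\sum_x\partial_t\varphi(\l t/L,x/L)\,\E Z_x(t)\,dt,
\end{equation}
where
\begin{equation}\label{L1}
\LL1=c\,e^{\l\o/2}(e^{-\theta\o}-1)=-\theta c\,\o+\frac{\theta^2-\theta\l}2\,c\,\o^2+O(|\theta|^3).
\end{equation}
Lemma \ref{l_H-1} with $\psi=\o$ then yields a constant $C_2$ such that
\begin{equation}\label{crude}
\Phi(s)-\Phi(0)\le C_2\big(\Phi(0)+\theta^2I\big).
\end{equation}
We take $A=2(C_2+1)$.

Suppose that no choice of $\l_0$ and $L_0$ works. Then there is a sequence of data with $\l\to0$ and $\l L\to\infty$, satisfying \eqref{super}, and there are times $s$ such that $\Phi(s)=A\Phi(0)$. We may assume that $\kappa\in\{-k,k\}$ is constant along the sequence. By \eqref{crude},
$$\Phi(0)\le\Phi(s)\le2C_2\theta^2I .$$
So \eqref{seq} holds, and we may pass to a subsequence as in Section \ref{s_weak}.

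By \eqref{L1} and \eqref{first},
$$\l^{-2}m^\l(\LL1)\longrightarrow-\frac\kappa2m\big(c\,\o(\xi+\kappa\o)\big)+\frac{\kappa^2-\kappa}2m(c\,\o^2)=-\frac\kappa2m\big(c\,\o(\o+\xi)\big).$$
By \eqref{super}, $-\kappa\,\partial_t\varphi\le\kappa\,\sigma(\partial_x\varphi)-k\delta$. We divide \eqref{growth} by $\l^2I$. Its left-hand side is non-negative, so Lemma \ref{l_fdt} gives, in the limit,
$$0\le-\kappa\int\big(\sigma(\a)-\sigma(p)\big)\,d\pi-k^2\int\big(d(\a)-d(p)\big)(\a-p)\,d\pi-k\delta .$$
By \eqref{k}, the right-hand side is at most $-k\delta/2$. This is a contradiction. \qed

\section{Ohm's law and hyperbolic limit}\label{s_ohm}

\subsection{Comparison with flat profiles}

\begin{prop}\label{p_flat}
For every $\delta\in(0,1)$ there are positive constants $M,k,C,\l_0,L_0$ with the following property. Let $\l\le\l_0$, $\l L\ge L_0$, $p\in[0,1]$ and $\vs\in\{-1,1\}$. Put
$$Y_\vs=\max_{|x|\le ML}\vs\,\big(h(0,x)-px\big).$$
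Then, for any initial law,
$$\E\exp\Big(k\l\big[\vs\,\big(h(L/\l,0)+\sigma(p)L\big)-Y_\vs-3\delta L\big]\Big)\le C\l L .$$
\end{prop}

\begin{proof}
By conditioning, we may assume that the initial height is deterministic. Choose $M\ge1$ such that $|\sigma(p')-\sigma(p)|\le\delta+M|p'-p|$ for all real $p,p'$. Let $\Theta$ be a smooth function that vanishes on $(-\infty,0]$, with $0\le\Theta'\le2$ everywhere and $\Theta'=2$ on $[\delta,\infty)$. Define
$$\varphi(t,x)=px-\sigma(p)t+\vs\big[2\delta t+\Theta(x-M(1-t))+\Theta(-x-M(1-t))\big].$$
The first and second derivatives of $\varphi$ are bounded by a constant that does not depend on $p$. Let $\Theta_1'$ and $\Theta_2'$ be the values of $\Theta'$ at the two arguments above. Then
$$\vs\big(\partial_t\varphi+\sigma(\partial_x\varphi)\big)\ge2\delta+M(\Theta_1'+\Theta_2')-\delta-M|\Theta_1'-\Theta_2'|\ge\delta .$$
So Proposition \ref{p_main} applies with $\kappa=\vs k$, provided $\Phi(0)$ is finite.

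The increments of $h(0,x)-px$ lie in $[-1,1]$, and $\Theta(x)\ge2(x-\delta)^+$. Therefore
$$\vs\big(h(0,x)-L\varphi(0,x/L)\big)\le Y_\vs+1+\delta L-\big(|x|-(M+\delta)L\big)^+ .$$
Taking $L_0\ge1$, we get $\Phi(0)\le CL\,e^{k\l(Y_\vs+\delta L)}$. On the other hand, $Z_x\ge e^{-C\l|x|}Z_0$ at all times. Hence
$$\E Z_0(L/\l)\le C\l\,\Phi(L/\l)\le C\l L\,e^{k\l(Y_\vs+\delta L)}.$$
Since $\varphi(1,0)=-\sigma(p)+2\vs\delta$, this is the claimed estimate.
\end{proof}

\subsection{Proof of Theorem \ref{t_ohm}}

Fix $\delta$ and $\l\le\l_0$. Normalize the height by $h(0,0)=0$, and apply Proposition \ref{p_flat} with $p=\rho$ and $L=\l t$. Then $h(L/\l,0)=-J_0(t)$. Let $X_\vs$ be the expression in square brackets in that proposition. By Jensen's inequality,
$$\E\,(X_\vs)^+\le(k\l)^{-1}\log(1+C\l L)=o(L)\qquad\hbox{as }t\to\infty .$$
Since the initial law has density $\rho$, the ratio $Y_\vs/L$ tends to $0$ almost surely. It lies in $[0,M]$, so $\E Y_\vs=o(L)$. Using both signs, we obtain
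$$\limsup_{t\to\infty}\ \E\big|J_0(t)/L-\sigma(\rho)\big|\le3\delta .$$
The constant $\l_0$ depends only on $\delta$, $F$ and $c$, and $\delta$ is arbitrary. This proves the first claim. For an invariant law we have $\E J_0(t)=jt$, which gives the second one. \qed

\subsection{Proof of Theorem \ref{t_euler}}

Let $\mathbb T\subset[0,\infty)$ be a countable dense set that contains $0$ and the time at which we want to prove convergence. Fix $t<t+s$ in $\mathbb T$, and fix $x\in\R$, $p\in[0,1]$, $\delta$ and $\vs$. We use the Markov property at time $tL/\l$ and apply Proposition \ref{p_flat} around the site $\lfloor xL\rfloor$, with $sL$ in place of $L$. Since $\l L\to\infty$, Markov's inequality shows that
\begin{equation}\label{comp}
\vs\big(U(t+s,x)+\sigma(p)s\big)\le\max_{|x'-x|\le Ms}\vs\big(U(t,x')-p(x'-x)\big)+4\delta s
\end{equation}
holds for $U=h^L$ with probability tending to $1$. Here $M=M(\delta)$.

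The functions $h^L(t,\cdot)$ are non-decreasing and $1$-Lipschitz. Together with \eqref{comp} at $t=0$, this shows that the family $(h^L(t,\cdot)\,;\,t\in\mathbb T)$ is tight in $C(\R)^{\mathbb T}$. Let $U$ be a limit in law along a subsequence. Then $U(0,\cdot)=u_0$. The failure of \eqref{comp} is an open condition. So, almost surely, $U$ satisfies \eqref{comp} for all times in $\mathbb T$, all rational $x,p,\delta$ and both signs.

Taking $p=0$ and $\delta=1/2$, we see that $U$ is Lipschitz in time. It therefore extends to a Lipschitz function on $[0,\infty)\times\R$. By continuity, \eqref{comp} holds for all $t\ge0$, $s>0$, $x\in\R$ and $p\in[0,1]$.

Let $\phi$ be of class $C^1$, and suppose that $\vs(U-\phi)$ has a local maximum at $(t_0,x_0)$, with $t_0>0$. The slope $p=\partial_x\phi(t_0,x_0)$ belongs to $[0,1]$, because $U$ is non-decreasing and $1$-Lipschitz in space. As $s\to0$, uniformly in $|x'-x_0|\le Ms$,
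$$\vs\big(U(t_0-s,x')-p(x'-x_0)\big)\le\vs\big(U(t_0,x_0)-s\,\partial_t\phi(t_0,x_0)\big)+o(s).$$
Inserting this in \eqref{comp} with $t=t_0-s$ gives
$$\vs\big(\partial_t\phi(t_0,x_0)+\sigma(p)\big)\le4\delta .$$
Since $\delta$ is arbitrary, $U$ is both a viscosity subsolution and a viscosity supersolution of \eqref{HJ}. For a continuous Hamiltonian that depends only on the gradient, there is at most one Lipschitz viscosity solution with a given initial condition \cite{CL}, \cite{Is}. Hence $U=u$ almost surely. All subsequences have the same deterministic limit, and the theorem follows. \qed

\section{Appendix A: the parabolic equation}

This appendix is not used in the proofs. It explains the choice of the weights by a formal computation. On the space scale $1/\l$ and the time scale $1/\l^2$, the height function should solve
$$\partial_tu+\sigma(\partial_xu)=\partial_x\big[d(\partial_xu)\big].$$
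Let $\varphi=px-\sigma(p)t$, and suppose that $u-\varphi$ is periodic in space. Integrating by parts over a period, and writing $\a=\partial_xu$, we find
$$\frac d{dt}\int e^{\kappa(u-\varphi)}dx=-\int e^{\kappa(u-\varphi)}\Big[\kappa\big(\sigma(\a)-\sigma(p)\big)+\kappa^2\big(d(\a)-d(p)\big)(\a-p)\Big]dx .$$
This is the continuum form of Lemma \ref{l_fdt}. By \eqref{k}, the integral grows at a rate that is small compared to $|\kappa|$ when $|\kappa|$ is large, which is a soft form of the maximum principle.

The usual maximum principle is of no help for the gas, because a very long system always contains regions where the equation is violated. The integrated version only involves an average, and it has to be checked on a single scale. This is why our estimates do not deteriorate as $L$ and $N$ grow.

\end{document}
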